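\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{subsct}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Linear systems on curves of small codimension in moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brill--Noether theorem counts the parameters of linear series on a general curve. J.~Harris conjectured that the count stays correct on families of curves whose codimension in $\M_g$ is bounded by a linear function of $g$. We prove this in codimension up to $g/3-1$, for every rank and degree, and with arbitrary ramification imposed at marked points. The count is known to fail in codimension about $g/2$. Our proof rests on a degeneration theorem for arbitrary subvarieties: if $g\geq 3k+3$, the closure of any subvariety of codimension $k$ in $\M_{g,n}$ contains any prescribed stable curve of genus $g-3k$, with $k$ smooth tails of genus $3$ attached.
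\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{subsct}\emph{Goal.}
Let $\mathcal H$ be a component of the Hilbert scheme whose general member is a smooth, irreducible, nondegenerate curve of degree $d$ and genus $g$ in $\P^r$. If $\mathcal H$ dominates $\M_g$, the Brill--Noether theorem gives
\[
\dim\mathcal H=(r+1)d-(r-3)(g-1).
\]
In \cite[pp.~142--143]{Ha} Harris conjectured that this formula persists whenever the image of $\mathcal H$ has codimension at most $\beta(g)$, for some function $\beta$ growing linearly with $g$. We prove the conjecture with $\beta(g)=g/3-1$.

Here is a sample of what follows. Curves of genus $90$ with a linear series of rank $9$ and degree $87$ exist, and the Brill--Noether number is $-30$. By Corollary~\ref{loci}, every component of the locus of these curves has codimension exactly $30$.
\end{subsct}

\begin{subsct}\emph{Some history.}
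The Brill--Noether theorem was proved by Griffiths and Harris \cite{GH}. Eisenbud and Harris extended it to pointed curves with their theory of limit linear series \cite{EH1}. They then used that theory to construct Weierstrass points occurring in the expected codimension, and asked for the limits of Weierstrass points on stable curves not of compact type \cite{EH2}. Esteves and Medeiros answered the question for two components meeting in general points \cite{EM}, and Amini, Esteves and Garcez treated arbitrary dual graphs \cite{AEG}.

These works say what happens to linear series once the degenerate curve is given, and they are most effective when its components are general. To apply them to an unknown locus of special curves one needs a further piece of information: which degenerate curves lie in the closure of the locus?

That information has been available in very small codimension. Let $\rho$ be the Brill--Noether number. Eisenbud and Harris showed that the curves carrying a series with $\rho\leq-2$ have codimension at least $2$ \cite{EH3}. Edidin showed that those with $\rho\leq-3$ have codimension at least $3$ if $g\geq12$ \cite{Ed}. Both arguments intersect the locus with test families in the boundary. We know of no published result covering all components and all ranks beyond these cases. In the other direction, Steffen proved that each component has codimension at most $-\rho$ \cite{St}, and Pflueger constructed \emph{some} component of the expected dimension for $-g+3\leq\rho<0$ \cite{Pf}.

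Harris wrote $g-4$ for $\beta(g)$, adding that the evidence only suggested linear growth. Indeed $g-4$ is too large: Ballico and Fontanari found components of excessive dimension in codimension about $g/2$ \cite{BF}. See \cite{Km} for recent work on such components.
\end{subsct}

\begin{subsct}\emph{The general approach.}
Let $Z\subseteq\M_{g,n}$ be any subvariety of codimension $k$. We do not use its equations. We intersect its closure with the boundary stratum $A\times F$, where $A:=\M_{g-3,n+1}$ and $F:=\M_{3,1}$, and show that the intersection projects onto a locus of codimension less than $k$ in $A$. So one of the $k$ conditions defining $Z$ can be moved onto a tail of genus $3$. After $k$ steps no condition is left on the main component.

Two things must be proved. First, the intersection is not empty. This follows from Harer stability, once we know that $Z$ has nonzero cohomology class. Second, the intersection is not a product $Y\times F$. If it were, the closure of $Z$ would have finitely many sheets near $Y\times F$, and we could take their barycenter. The first Taylor coefficient of the barycenter would give an affine connection on a curve of genus $3$, or else the second would give a holomorphic family of projective connections over $\M_3$. Neither exists.

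Several ingredients have precedents. The class $\lambda_g\lambda_{g-1}$ is Faber's tool for integrating over $\M_g$ \cite{Fa}, and Chern forms of the Hodge bundle were used to restrict subvarieties by Keel and Sadun \cite{KS}. Averaging over the sheets of a cycle is a basic device in Barlet's work \cite{Ba}. The idea of looking for an obstruction in an infinitesimal neighborhood of the boundary comes from Keel's proof that the relative dualizing sheaf of the universal curve is not semiample in characteristic zero \cite[\S3]{Ke}.
\end{subsct}

\begin{subsct}\emph{Results.}
Let $Z\subseteq\M_{g,n}$ be a subvariety of codimension $k$, with $g\geq3k+3$. Theorem~\ref{degeneration} says that for \emph{every} stable $(n+k)$-pointed curve of genus $g-3k$, of compact type or not, one can attach smooth tails of genus $3$ at the last $k$ points and obtain a curve in the closure of $Z$. The tails can be chosen outside any given subset of codimension $2$ of $\M_{3,1}$.

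Theorem~\ref{main} is the Brill--Noether theorem in codimension $k$. It says that every component of the universal space of linear series with given ramification at $n$ points has the expected dimension, provided its image in $\M_{g,n}$ has codimension at most $g/3-1$. The rank, the degree, the number of points and the ramification are unrestricted. There are three consequences.
\begin{enumerate}
\item Harris's conjecture holds with $\beta(g)=g/3-1$ (Corollary~\ref{hilbert}).
\item Every Brill--Noether locus has codimension at least $\min(-\rho,\lfloor g/3\rfloor)$. If $0<-\rho\leq g/3$, it has pure codimension $-\rho$ (Corollary~\ref{loci}).
\item Every Weierstrass point of weight at most $g/3$ is dimensionally proper (Corollary~\ref{weierstrass}).
\end{enumerate}
The linear order of the bound is optimal. We do not determine the best constant, which lies between $1/3$ and $1/2$; see Example~\ref{sharp}. Nor do we address smoothness or irreducibility of the components.
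\end{subsct}

\begin{subsct}\emph{An overview.}
In Section~2 we bound the dimension of the space of linear series near a curve with tails of genus $3$. In Section~3 we show that subvarieties of codimension at most $g-3$ have nonzero class. In Section~4 we fix the set-up and compare two systems of plumbing coordinates. Section~5 contains a local lemma on barycenters. In Section~6 we prove the degeneration theorem, and in Section~7 the dimension theorem. Section~8 treats Weierstrass points and the optimality of the bound.
\end{subsct}

\begin{subsct}\emph{Notation.}
We work over $\C$, with rational coefficients for cohomology. We write $\M_{g,n}\subseteq\Mb_{g,n}$ for the stacks of smooth and of stable pointed curves. A \emph{subvariety} is closed and irreducible, and is identified with its image in the coarse space. A bar denotes closure in $\Mb_{g,n}$. A \emph{chart} is the base of a Kuranishi family. A set whose dimension is bounded by a negative number is empty.
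\end{subsct}

\section{Limit linear series on curves with tails}

\begin{subsct}\label{series}\emph{Linear series.}
Fix integers $r,d\geq0$. A \emph{vanishing sequence} is a sequence $a$ of integers $0\leq a_0<\dots<a_r\leq d$. Put $|a|:=\sum(a_j-j)$. Let $(C,p_1,\dots,p_n)$ be a smooth pointed curve of genus $g$, and $\ba=(a^1,\dots,a^n)$ a list of vanishing sequences. Let $G^r_d(C;\ba)$ be the projective scheme of linear series of rank $r$ and degree $d$ whose orders at each $p_i$ are termwise at least $a^i$. Set
\[
\rho:=g-(r+1)(g-d+r)-\sum_i|a^i|.
\]
These schemes are the fibers of a proper map $\G^r_d(\ba)\to\M_{g,n}$. By its determinantal description, every component of $\G^r_d(\ba)$ has dimension at least $3g-3+n+\rho$; see \cite[\S3]{EH1}. By \cite[Thm.~4.5]{EH1}, a general pointed curve satisfies
\begin{equation}\label{BN}
\dim G^r_d(C;\ba)\leq\rho.
\end{equation}
In particular, so does $\P^1$ with any two distinct points.

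Let $\Sigma_0\subseteq\M_{3,1}$ be the locus of $(T,q)$ with $K_T\sim4q$. It consists of hyperflexes of plane quartics and Weierstrass points of hyperelliptic curves, and is closed of codimension $2$.
\end{subsct}

\begin{lemma}\label{genus3}
If $(T,q)\in\M_{3,1}-\Sigma_0$, then $\dim G^r_d(T;a)\leq\rho+1$ for all $r$, $d$ and $a$.
\end{lemma}

\begin{proof}
For a line bundle $L$, let $O(L)$ be the set of integers $m$ such that $h^0(L-mq)>h^0(L-(m+1)q)$, and put
\[
w(L):=\sum_{m\in O(L)}h^1(L-mq).
\]
Fix $L$ of degree $d$. Suppose $V\subseteq H^0(L)$ has vanishing sequence exactly $b\geq a$. Then the $b_j$ are distinct elements of $O(L)$. Choosing a basis of $V$ from the highest order down, we see that such $V$ depend on at most
\[
\sum_{j=0}^r\big(h^0(L-b_jq)-(r+1-j)\big)\leq\rho-3+w(L)
\]
parameters; the inequality is Riemann--Roch. So it is enough to show that the $L$ with $w(L)=w$ form a set of dimension at most $4-w$.

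Twisting by $q$ does not change $w(L)$, so assume $d=2$. Put $L':=K_T-L$. Then $h^0(L)=h^0(L')$. By Riemann--Roch, $m\in O(L)$ if and only if $-1-m\notin O(L')$. By duality, $w(L)$ is the number of pairs $(m,m')\in O(L)\times O(L')$ with $m+m'\geq0$.

If $h^0(L)=0$, then $w(L)=0$. If $h^0(L)=2$, then $L=L'$ is the hyperelliptic bundle. As $q$ is not a Weierstrass point, $O(L)=\{1,0,-3,-4,\dots\}$ and $w(L)=4$. There is at most one such $L$.

Finally, suppose $h^0(L)=1$. Let $D\in|L|$ and $D'\in|L'|$ have multiplicities $m$ and $m'$ at $q$. Counting pairs gives $w(L)=1+m+m'$. Since $D+D'$ is canonical and $(T,q)\notin\Sigma_0$, we have $w(L)\leq4$. Those $L$ with $w(L)\leq2$ lie on the theta divisor, which has dimension $2$. If $w(L)\geq3$, then $D+D'$ is the unique canonical divisor containing $2q$, which leaves finitely many $L$.
\end{proof}

\begin{proposition}\label{tails}
Preserve \ref{series}. Let $(C,p_1,\dots,p_n,q_1,\dots,q_k)$ be a smooth pointed curve of genus $g-3k$ that satisfies \eqref{BN} for the given $r,d$ and all lists of vanishing sequences. Form $X\in\Mb_{g,n}$ by attaching at each $q_i$ a curve in $\M_{3,1}-\Sigma_0$. If $Z\subseteq\M_{g,n}$ is a subvariety and $X\in\ol Z$, then the general fiber of $\G^r_d(\ba)$ over $Z$ has dimension at most $\rho+k$.
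\end{proposition}

\begin{proof}
Choose a family over $B:=\operatorname{Spec}\C[[t]]$ with special fiber $X$ and generic fiber $X_\eta$ in $Z$. By semicontinuity it suffices to bound the dimension of $G^r_d(X_\eta;\ba)$. Resolve the total space. The new special fiber $X'$ is $X$ with chains of rational curves inserted at its nodes, and is of compact type.

For each component $E$ of $X'$, consider the pairs $(L,V)$ on the fibers over $B$ such that $L$ has degree $d$ on $E$ and degree $0$ on the other components, and $V\subseteq H^0(L)$ has dimension $r+1$. They form a projective $B$-scheme $G_E$. All the $G_E$ have the same generic fiber. Let $H$ be the closure of $G^r_d(X_\eta;\ba)$, embedded diagonally in the product of the $G_E$. Its special fiber $H_0$ has the same dimension as its generic fiber.

A point of $H_0$ restricts to a linear series $\ell_E$ on each $E$. These series determine the point, because the line bundles involved are twists of one another and $X'$ is of compact type. They satisfy the conditions $\ba$ at the $p_i$. At each node, their vanishing sequences $c$ and $c'$ on the two branches satisfy $c_j+c'_{r-j}\geq d$, by \cite[Prop.~2.1]{EH1}. (A base change may be needed to apply that result. The inequalities pass through the rational chains it introduces.)

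Thus $H_0$ injects into a finite union of products $\prod_EG^r_d(E;\ba_E)$, in each of which the two sequences at every node satisfy $c_j+c'_{r-j}=d$. Then $|c|+|c'|=(r+1)(d-r)$, so the Brill--Noether numbers $\rho_E$ of the factors add up to $\rho$. The factors for $C$ and for the rational curves have dimension at most $\rho_E$. Those for the $k$ tails have dimension at most $\rho_E+1$, by Lemma~\ref{genus3}.
\end{proof}

\section{A positivity lemma}

\begin{lemma}\label{nonzero}
If $Z\subseteq\M_{g,n}$ is a subvariety of codimension $k\leq g-3$, then its class in $H^{2k}(\M_{g,n})$ is not zero.
\end{lemma}

\begin{proof}
Let $\lambda_j$ be the Chern classes of the Hodge bundle. For $i\leq n$, let $\psi^{(i)}$ be the pull-back to $\Mb_{g,n}$ of the cotangent class $\psi_i$ on $\Mb_{g,i}$. Put
\[
\theta_n:=\lambda_g\lambda_{g-1}\lambda_1^{g-2-k}\psi^{(1)}\cdots\psi^{(n)}.
\]
Its degree is $\dim Z$. The proof has three steps.

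\emph{Step 1}: The class $\theta_n$ vanishes on the boundary. On the divisor of irreducible nodal curves, $\lambda_g=0$. On a divisor where the genus splits into two positive parts, $\lambda_g\lambda_{g-1}=0$, by Mumford's relation $\lambda_h^2=0$ in each genus $h>0$; see \cite{Fa}. There remain the divisors of curves with a rational tail carrying a set $S$ of marked points. There the $|S|-1$ classes $\psi^{(i)}$ with $i\in S-\{\min S\}$ are pulled back from $\Mb_{0,|S|+1}$, which has dimension $|S|-2$. So their product vanishes.

Hence $\theta_n$ vanishes on the normalization of the boundary. By purity it vanishes on the boundary itself \cite[Prop.~8.2.7]{De}, and so comes from a class with compact support in $\M_{g,n}$. It is thus enough to prove that
\begin{equation}\label{positive}
\int_{\ol Z}\theta_n>0.
\end{equation}

\emph{Step 2}: We prove \eqref{positive} for $n=0$. Let $\wt Z\to\ol Z$ be a generically finite map from a smooth projective variety that carries the family of stable curves, with singular fibers over a divisor with normal crossings. The Chern numbers of the Hodge bundle on $\wt Z$ are the integrals of the corresponding products of Chern forms $c_j$ of the Hodge metric over the smooth locus; see \cite[Cor.~5.23]{CKS} and \cite[\S5]{Ko}.

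Let $z\in\wt Z$ represent a smooth curve $C$. For $\phi\in H^0(2K_C)$, let $[\phi]$ be its image in $T_z^*\wt Z$, and put $|\phi|^2:=i[\phi]\wedge\ol{[\phi]}$. Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of $H^0(K_C)$. Up to transposition and a positive constant, the curvature matrix at $z$ is
\[
\Theta_{ab}=i\sum_m[\omega_a\omega_m]\wedge\ol{[\omega_b\omega_m]}.
\]
Let $\eta=\sum x_m\omega_m$, where the $x_m$ are independent standard complex Gaussian variables. For $I\subseteq\{1,\dots,g\}$, Wick's formula gives
\[
\det(\Theta_{ab})_{a,b\in I}=\mathbb E\prod_{a\in I}|\omega_a\eta|^2,
\]
the signs in the determinant arising from the reordering of $1$-forms. Now $c_j$ is a positive multiple of the sum of these minors over $|I|=j$. So the top form $c_gc_{g-1}c_1^{g-2-k}$ is everywhere nonnegative. It is positive at $z$ if
\begin{enumerate}
\item the products $\omega_a\omega_b$ span $T^*_z\wt Z$, and
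\item for some $\eta,\eta'$, the image of $\eta H^0(K_C)+\eta'H^0(K_C)$ in $T^*_z\wt Z$ has dimension $2g-1$, and that of $\eta H^0(K_C)$ has dimension $g$.
\end{enumerate}

Take $z$ general. Then $H^0(2K_C)\to T^*_z\wt Z$ is surjective, with kernel $N$ of dimension $k$. Since $k<g-2$, the curve $C$ is not hyperelliptic, and (1) is Noether's theorem. Let $D$ be a general effective divisor of degree $k$. Then $N\cap H^0(2K_C-D)=0$ and $h^0(D)=1$. Also, $|K_C-D|$ has no base points, by the general position theorem. Let $\eta,\eta'$ span a pencil in it without base points. The multiplication map
\[
\langle\eta,\eta'\rangle\otimes H^0(K_C)\longrightarrow H^0(2K_C-D)
\]
has kernel $H^0(D)$. So its image has dimension $2g-1$ and meets $N$ trivially. This gives (2).

\emph{Step 3}: We prove \eqref{positive} by induction on $n$. Let $\pi\colon\Mb_{g,n}\to\Mb_{g,n-1}$ forget the last point, so that $\theta_n=\psi_n\cdot\pi^*\theta_{n-1}$. We claim that $\pi_*(\psi_n\cap[\ol Z])$ is numerically equivalent to an effective cycle of codimension $k$ with a component meeting $\M_{g,n-1}$. Components in the boundary contribute zero by Step~1, so the claim finishes the induction.

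If $\ol Z$ is a union of fibers of $\pi$, the push-forward is a positive multiple of $[\pi(\ol Z)]$. Otherwise $\pi$ is generically finite on $\ol Z$. By \cite[Thm.~0.4]{Ke}, $\psi_n$ is nef, and is big on every subvariety not contained in the boundary. So on the normalization of $\ol Z$, a multiple of $\psi_n$ is the sum of an effective divisor and a general very ample one. The latter meets $\M_{g,n}$ and is not contracted by $\pi$. The claim follows.
\end{proof}

\section{Set-up}

\begin{subsct}\label{setup}\emph{The boundary stratum.}
Let $Z\subseteq\M_{g,n}$ be a subvariety of codimension $k\geq1$, where $g\geq3k+3$. Put
\[
A:=\M_{g-3,n+1},\qquad F:=\M_{3,1},
\]
and let $\xi\colon A\times F\to\Mb_{g,n}$ be the map that glues the last marked points. Put $Z':=\xi^{-1}(\ol Z)$. For $u\in F$, let $Z'_u\subseteq A$ be the fiber of $Z'$ over $u$. Locally $\xi$ is the inclusion of a smooth branch of the boundary, and no branch of $\ol Z$ lies in the boundary. So $Z'$ is empty or has pure codimension $k$ in $A\times F$.
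\end{subsct}

\begin{subsct}\label{plumbing}\emph{Plumbing charts.}
Take a Kuranishi family of smooth $n$-pointed curves $C_c$ of genus $g-3$, where $c$ stands for coordinates on the base. On a small open subset of the total space, away from the sections, choose a holomorphic function $\zeta$ that is a coordinate along the fibers. This open subset is a chart of $A$ with coordinates $(c,x)$, where $x$ is the value of $\zeta$ at the last marked point.

Likewise, let $U$ be an open subset of the total space of a Kuranishi family of smooth curves of genus $3$, and $w$ a holomorphic function on $U$ that is a coordinate along the fibers. Then $U$ is a chart of $F$. Write $T_u$ for the fiber through $u\in U$.

For small $t$, remove discs from $C_c$ and $T_u$ and join the two surfaces by the relation
\[
(\zeta-x)\,(w-w(u))=t.
\]
Near $t=0$ this gives a chart of $\Mb_{g,n}$ with coordinates $(c,x,u,t)$, which restricts to $\xi$ on $t=0$; see \cite[Ch.~XI, \S3]{ACG}. We keep $\zeta$ fixed and call this the \emph{$w$-chart}.

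Let $\sigma=\sigma(c,x)$ be the Schiffer variation of the $n$-pointed curve $C_c$ at $\zeta=x$. It is the tangent vector obtained by regluing a disc with coordinate $z'$ according to $\zeta-x=z'+\varepsilon/z'$, and differentiating at $\varepsilon=0$. A cotangent vector at $c$ is a quadratic differential $\phi(\zeta)\,d\zeta^2$ in $H^0(2K+\sum p_i)$. Its value on $\sigma$ is $\phi(x)$, up to a nonzero constant.

If $\wt w$ is another function like $w$ on $U$, define functions $\gamma,\alpha,\beta$ of $u$ by the expansion along $T_u$
\[
\wt w-\wt w(u)=\gamma\,(s+\alpha s^2+\beta s^3+\cdots),\qquad s:=w-w(u).
\]
Writing $\partial_w$ for differentiation along the fibers and $\{\wt w,w\}$ for the Schwarzian derivative, we have
\begin{equation}\label{jets}
\gamma=\partial_w\wt w,\qquad\partial_w\gamma=2\alpha\gamma,\qquad\{\wt w,w\}=6(\beta-\alpha^2).
\end{equation}
\end{subsct}

\begin{lemma}\label{transition}
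Preserve \ref{plumbing}. Let $(\wt c,\wt x,\wt u,\wt t)$ be the coordinates of the $\wt w$-chart, and put $\tau:=\wt t/\gamma(\wt u)$. The transition to the $w$-chart satisfies
\begin{gather*}
c\equiv\wt c+(\alpha^2-\beta)\tau^2\sigma,\qquad u\equiv\wt u,\qquad t\equiv\tau\pmod{\tau^3},\\
x\equiv\wt x-\alpha\tau\pmod{\tau^2},
\end{gather*}
where $\alpha,\beta$ are evaluated at $\wt u$ and $\sigma$ at $(\wt c,\wt x)$.
\end{lemma}

\begin{proof}
Let $X$ be the curve with coordinates $(\wt c,\wt x,\wt u,\wt t)$, and put $s:=w-w(\wt u)$. It is glued by the relation $(\zeta-\wt x)(s+\alpha s^2+\beta s^3+\cdots)=\tau$. Use $z':=\tau/s$ as coordinate on its neck. On a fixed small annulus in the $z'$-plane, the relation becomes
\[
\zeta-(\wt x-\alpha\tau)=z'+\tau^2G.
\]
Here $G$ is holomorphic in $z'$ and in all the parameters, and $G=(\alpha^2-\beta)/z'$ when $\tau=0$.

Introduce an independent parameter $\varepsilon$. Let $C^\varepsilon$ be the curve obtained from $C_{\wt c}$ by removing a disc and gluing in the $z'$-disc according to
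\[
\zeta-(\wt x-\alpha\tau)=z'+\varepsilon G.
\]
Mark it at $z'=0$. Its coordinates in the chart of $A$ are holomorphic in all the parameters, and satisfy
\[
c^\varepsilon\equiv\wt c+\varepsilon(\alpha^2-\beta)\sigma\pmod{\varepsilon\tau,\ \varepsilon^2},\qquad
x^\varepsilon\equiv\wt x-\alpha\tau\pmod{\varepsilon}.
\]
Join $C^\varepsilon$ to $T_{\wt u}$ by the relation $z's=\tau$. Let $\Psi$ be the coordinates of the resulting curve in the $w$-chart; they are holomorphic in all the parameters.

We have $\Psi=(c^\varepsilon,x^\varepsilon,\wt u,\tau)$ in two cases. This holds when $\tau=0$, since a nodal curve does not depend on the local coordinates at its node. It also holds when $\varepsilon=0$, since then $z'=\zeta-x^\varepsilon$. So the difference of the two sides is divisible by $\varepsilon\tau$. Setting $\varepsilon=\tau^2$ recovers $X$ and proves the lemma.
\end{proof}

\section{Barycenters}

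\begin{subsct}\label{means}\emph{Means.}
Let $(v,f,t)$ be coordinates on $\C^e\times\C^k\times\C$. Let $S$ be a germ of analytic set at the origin, of pure dimension $e+1$, such that, as sets,
\[
S\cap\{t=0\}=\{f=0,\ t=0\}.
\]
Then $(v,t)\colon S\to\C^{e+1}$ is a finite branched covering near the origin. For a holomorphic function $\varphi$, let $\langle\varphi\rangle(v,t)$ be the arithmetic mean of $\varphi$ over the fiber. Each point is counted with the multiplicity with which $S$ meets the level manifold of $(v,t)$ there. The mean is the trace divided by the degree, so it is holomorphic. Clearly $\langle\varphi\rangle(v,0)=\varphi(v,0,0)$.
\end{subsct}

\begin{lemma}\label{barycenter}
Preserve \ref{means}, and let $j\geq1$. Let $v'$ and $t'$ be holomorphic, with $v'\equiv v\pmod{t^j}$ and $t'\equiv t\pmod{t^{j+1}}$. Let $\langle\,\cdot\,\rangle'$ denote the mean over the fibers of $(v',t')$. Then, for every holomorphic $\chi$ with values in $\C^k$,
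\[
\langle f+t^j\chi\rangle'(v,t)\equiv\langle f\rangle(v,t)+t^j\chi(v,0,0)\pmod{t^{j+1}}.
\]
\end{lemma}

\begin{proof}
Since $t'/t$ is a unit, we may write $v'=v+t'^jP$ and $t'=t(1+t'^jQ)$ with $P,Q$ holomorphic. For small $s\in\C$, put
\[
\pi_s:=\big(v+sP,\ t(1+sQ)\big).
\]
The map $(p,s)\mapsto(\pi_s(p),s)$ is a finite branched covering from $S\times\C$ to $\C^{e+2}$ near the origin. So the mean $M(s,v,t)$ of $f$ over the fibers of $\pi_s|_S$ is holomorphic in $(s,v,t)$. It vanishes for $t=0$, because those fibers lie in $S\cap\{t=0\}$. Hence $M(s,v,t)-M(0,v,t)$ is divisible by $st$.

The level manifold $(v',t')=(v_0,t_0)$ is contained in the level manifold $\pi_s=(v_0,t_0)$ for $s=t_0^j$. Near the origin both are graphs over the $f$-space, so they coincide. Therefore
\[
\langle f\rangle'(v,t)=M(t^j,v,t)\equiv M(0,v,t)=\langle f\rangle(v,t)\pmod{t^{j+1}}.
\]
Finally, $t^j\chi=t'^j\chi'$, where $\chi'$ is holomorphic and agrees with $\chi$ on $t=0$. So $\langle t^j\chi\rangle'=t^j\langle\chi'\rangle'\equiv t^j\chi(v,0,0)$ modulo $t^{j+1}$.
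\end{proof}

\section{Degeneration}

\begin{lemma}\label{nonempty}
Preserve \ref{setup}. Then $Z'_u\neq\emptyset$ for every $u\in F$.
\end{lemma}

\begin{proof}
Put $h:=g-3$. Let $\Gamma^n_{h,b}$ be the mapping class group of a surface of genus $h$ with $b$ boundary circles and $n$ labeled points. Gluing in a surface of genus $3$ with one boundary circle gives a map $\Gamma^n_{h,1}\to\Gamma^n_{g,0}$. By Harer's stability theorem \cite{Hr}, with the range of Boldsen and Randal-Williams, this map is surjective on $H_i$ for $i\leq2h/3$. (Compose the maps in \cite[Thms.~1.1 and 1.2]{Wa}; the extension to marked points is stated just after those theorems.) Our hypothesis says that $2k\leq2h/3$.

By Lemma~\ref{nonzero}, the class $[Z]$ pairs nontrivially with some element of $H_{2k}(\M_{g,n})=H_{2k}(\Gamma^n_{g,0})$. So there is a finite complex $K$ carrying a bundle of $n$-pointed surfaces of genus $h$, each with a parameterized disc, with the following property. When the disc is replaced by a fixed surface of genus $3$, the resulting map $K\to\M_{g,n}$ pulls $[Z]$ back to a nonzero class.

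Give the fibers continuously varying complex structures that are standard on the discs. Plumb them to the fixed curve $u$, with real parameter $t$. We obtain a continuous map $K\times[0,\varepsilon)\to\Mb_{g,n}$. For $t>0$ it pulls $[Z]$ back to a nonzero class, so its image meets $Z$. Since $K$ is compact, the image of $K\times\{0\}$ meets $\ol Z$. That image lies in $\xi(A\times\{u\})$.
\end{proof}

\begin{lemma}\label{complete}
Let $\Sigma\subseteq\M_{3,1}$ be closed of codimension at least $2$. Any two points of $\M_{3,1}-\Sigma$ lie on an irreducible complete curve contained in $\M_{3,1}-\Sigma$. Also, $\M_3$ contains complete curves.
\end{lemma}

\begin{proof}
Let $P$ be an irreducible projective variety and $Q\subseteq P$ closed of codimension at least $2$. Any finite subset of $P-Q$ lies on an irreducible complete curve missing $Q$: blow up the subset and cut with general very ample divisors.

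Apply this first to the Satake compactification of $\M_3$, whose boundary has codimension $2$. Let $Q$ be the union of the boundary and the set of curves whose entire fiber lies in $\Sigma$. We get a complete curve $B\subseteq\M_3$ through the images of the two points, and through a point outside the image of $\Sigma$. The preimage of $B$ in the coarse space of $\M_{3,1}$ is an irreducible projective surface meeting $\Sigma$ in a finite set. Apply the same remark to this surface.
\end{proof}

\begin{lemma}\label{projective}
There is no holomorphic family of projective connections on the fibers of $\M_{3,1}\to\M_3$.
\end{lemma}

\begin{proof}
This is known; see \cite{Se}, where the statement for families over complete curves is credited to S.~Zhao. We recall an argument. Such a family is an equivariant holomorphic section $R$ of the bundle of projective structures over Teichm\"uller space. The difference of two sections of this bundle is a $(1,0)$-form. Let $R_0$ be the Fuchsian section and $R_1$ a quasi-Fuchsian one, which is holomorphic. By \cite[Thm.~7.1]{Mc}, $\ol\partial(R_0-R_1)$ is a nonzero constant multiple of the Weil--Petersson form. Hence so is $\ol\partial(R_0-R)$. But $R_0-R$ descends to $\M_3$. By Stokes' theorem, a complete curve in $\M_3$ would have zero area, contradicting Lemma~\ref{complete}.
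\end{proof}

\begin{proposition}\label{noproduct}
Preserve \ref{setup}. Let $\Sigma\subseteq F$ be closed of codimension at least $2$. Then the sets $Z'_u$, for $u\in F-\Sigma$, are not all equal.
\end{proposition}

\begin{proof}
Suppose they all equal $Y$. By Lemma~\ref{nonempty}, $Y$ is not empty. By \ref{setup}, it has pure codimension $k$ in $A$. Choose a chart $(c,x)$ of $A$ at a smooth point of $Y$. After shrinking it, choose functions $f=(f_1,\dots,f_k)$ and $v$ that together are coordinates, with $Y=\{f=0\}$.

Consider $\ol Z$ in a $w$-chart, near a point $(y,u,0)$ with $y\in Y$ and $u\notin\Sigma$. It satisfies the hypotheses of \ref{means}, with $(v,u)$ in the role of $v$. Write
\[
\langle f\rangle=b(v,u,t)=b_1(v,u)\,t+b_2(v,u)\,t^2+\cdots.
\]
The germs obtained at different points $(y,u,0)$ patch. So $b_1$ and $b_2$ are holomorphic for $y\in Y$ and $u\in U-\Sigma$, and they extend across $\Sigma$ by Hartogs' theorem. They depend on $w$, but are compatible with isomorphisms between families of curves of genus $3$ that preserve $w$.

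Let $\wt w$ be a second function on $U$. Use tildes for the corresponding objects, so that $\wt f=f(\wt c,\wt x)$ and $\wt v=v(\wt c,\wt x)$. We compare $b$ with $\wt b$ in two steps.

\emph{Step 1}: We show that $\partial f/\partial x=0$ along $Y$. By Lemma~\ref{transition},
\[
v\equiv\wt v,\quad u\equiv\wt u\pmod\tau,\qquad
t\equiv\tau,\quad f\equiv\wt f-\alpha\tau\,\frac{\partial f}{\partial x}\pmod{\tau^2}.
\]
The mean of $\wt f$ over the fibers of $(\wt v,\wt u,\tau)$ is $\wt b(\wt v,\wt u,\gamma\tau)$. So Lemma~\ref{barycenter} with $j=1$ gives
\[
b_1=\gamma\,\wt b_1-\alpha\,\frac{\partial f}{\partial x}\Big|_Y.
\]
Suppose $e:=\partial f_i/\partial x$ is not zero at some $y\in Y$. Let $h(u)$ be the $i$th component of $-2b_1(y,u)/e$. By \eqref{jets},
\[
h\,dw=\wt h\,d\wt w+d\log\gamma
\]
along each fiber $T$. Take a nonzero meromorphic differential $\phi\,dw$ on $T$. Then the local forms $d\log\phi-h\,dw$ patch to a meromorphic differential on $T$. Its residues add up to $\deg K_T=4$, which is absurd.

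\emph{Step 2}: By Step~1, after shrinking the chart, $Y$ is a union of discs $c=\text{const}$. So we may choose $f$ to depend on $c$ alone, and $v=(v_0(c),x)$. At a point of $Y$, the covector $df_1$ is a nonzero quadratic differential on $C_c$. Hence, by \ref{plumbing}, there is $y\in Y$ at which
\[
e:=df_1(\sigma)\neq0.
\]

By Lemma~\ref{transition}, the functions $(v_0,x,u)$ agree with $(\wt v_0,\wt x-\alpha\tau,\wt u)$ modulo $\tau^2$, and
\[
t\equiv\tau,\qquad f\equiv\wt f+(\alpha^2-\beta)\tau^2df(\sigma)\pmod{\tau^3}.
\]
The map $(\wt v_0,\wt x-\alpha\tau,\wt u,\tau)$ has the same level manifolds as $(\wt v_0,\wt x,\wt u,\wt t)$. So Lemma~\ref{barycenter} with $j=2$ gives
\[
b(v_0,x,u,t)\equiv\wt b(v_0,x+\alpha t,u,\gamma t)+(\alpha^2-\beta)t^2df(\sigma)|_Y\pmod{t^3}.
\]
Keep only the first components, and compare coefficients. We get $b_1=\gamma\wt b_1$ along $Y$, and at $y$,
\[
b_2=\gamma^2\,\wt b_2+\alpha\,\partial_xb_1+(\alpha^2-\beta)e.
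\]
Differentiating the first relation and using \eqref{jets}, we get
\[
\partial_w\partial_xb_1=\gamma^2\,\partial_{\wt w}\partial_x\wt b_1+2\alpha\,\partial_xb_1.
\]
Therefore the holomorphic function on $U$
\[
R:=-\frac6e\Big(b_2-\frac12\,\partial_w\partial_xb_1\Big)(y,\,\cdot\,)
\]
satisfies
\[
R=\gamma^2\wt R+6(\beta-\alpha^2)=(\partial_w\wt w)^2\,\wt R+\{\wt w,w\}.
\]
This is the transformation law of a projective connection. The function $R$ is defined for every $U$ and $w$, compatibly with isomorphisms, and so contradicts Lemma~\ref{projective}.
\end{proof}

\begin{theorem}\label{degeneration}
Let $Z\subseteq\M_{g,n}$ be a subvariety of codimension $k$, where $g\geq3k+3$. Let $\Sigma\subseteq\M_{3,1}$ be closed of codimension at least $2$. For every stable pointed curve
\[
(C,p_1,\dots,p_n,q_1,\dots,q_k)\in\Mb_{g-3k,n+k}
\]
there are $u_1,\dots,u_k\in\M_{3,1}-\Sigma$ such that the curve obtained by attaching $u_i$ at $q_i$, for each $i$, lies in $\ol Z$.
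\end{theorem}

\begin{proof}
We use induction on $k$, for all $g$ and $n$ at once. The case $k=0$ is trivial. Let $k\geq1$ and preserve \ref{setup}. By Proposition~\ref{noproduct}, there are $u,u'\in F-\Sigma$ with $Z'_u\neq Z'_{u'}$. By Lemma~\ref{complete}, they lie on an irreducible complete curve $F'\subseteq F-\Sigma$.

Since $A\times F$ is smooth, every component of $Z'\cap(A\times F')$ has codimension at most $k$ in $A\times F'$. The image of such a component in $A$ is a subvariety $Y$, as $F'$ is complete. If $Y$ has codimension at least $k$, the component must be $Y\times F'$. This cannot hold for all components, because $Z'_u\neq Z'_{u'}$. So the image of $Z'\cap(A\times F')$ contains a subvariety $Z_1\subseteq A$ of codimension $k-1$.

Consider the points of $\Mb_{g-3,n+1}$ that give a curve in $\ol Z$ when glued to some member of $F'$. They form a closed set, again because $F'$ is complete. This set contains $Z_1$, and hence $\ol Z_1$.

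Now $g-3\geq3(k-1)+3$. Apply the induction hypothesis to $Z_1$, with $q_k$ as the last of its $n+1$ marked points. We get tails at $q_1,\dots,q_{k-1}$, outside $\Sigma$, that turn $C$ into a curve in $\ol Z_1$. Attaching a suitable member of $F'$ at $q_k$ gives a curve in $\ol Z$.
\end{proof}

\section{The dimension theorem}

\begin{theorem}\label{main}
Preserve \ref{series}, with $r$, $d$, $n$ and $\ba$ arbitrary. Let $k\leq g/3-1$.
\begin{enumerate}
\item If $Z\subseteq\M_{g,n}$ is a subvariety of codimension $k$, then the general member $C$ of $Z$ satisfies $\dim G^r_d(C;\ba)\leq\rho+k$. In particular, $G^r_d(C;\ba)$ is empty if $\rho<-k$.
\item If $\mathcal W$ is an irreducible component of $\G^r_d(\ba)$ whose image in $\M_{g,n}$ has codimension $k$, then
\[
\dim\mathcal W=3g-3+n+\rho.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For fixed $r$ and $d$ there are finitely many vanishing sequences. So a general curve in $\M_{g-3k,n+k}$ satisfies \eqref{BN} for all lists of them. Apply Theorem~\ref{degeneration} to such a curve, with $\Sigma=\Sigma_0$. We obtain $X\in\ol Z$ as in Proposition~\ref{tails}, and Statement~1 follows.

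For Statement~2, let $Z$ be the image of $\mathcal W$. By Statement~1,
\[
\dim\mathcal W\leq(3g-3+n-k)+(\rho+k).
\]
The opposite inequality holds for every component, as recalled in \ref{series}.
\end{proof}

\begin{corollary}\label{hilbert}
Let $\mathcal H$ be a component of the Hilbert scheme whose general member is a smooth, irreducible, nondegenerate curve of degree $d$ and genus $g$ in $\P^r$. If the image of $\mathcal H$ in $\M_g$ has codimension at most $g/3-1$, then
\[
\dim\mathcal H=(r+1)d-(r-3)(g-1).
\]
\end{corollary}

\begin{proof}
The smooth, irreducible, nondegenerate curves form a $\mathrm{PGL}_{r+1}$-torsor over the open part of $\G^r_d$ where the series is very ample. By Theorem~\ref{main} with $n=0$, we get $\dim\mathcal H=3g-3+\rho+(r+1)^2-1$, which is the stated number.
\end{proof}

\begin{corollary}\label{loci}
Let $\rho=g-(r+1)(g-d+r)<0$, and let $\M^r_{g,d}\subseteq\M_g$ be the locus of curves with a linear series of rank $r$ and degree $d$. Every component of $\M^r_{g,d}$ has codimension at least $\min(-\rho,\lfloor g/3\rfloor)$. If $-\rho\leq g/3$, every component has codimension exactly $-\rho$.
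\end{corollary}

\begin{proof}
If a component has codimension $k<\lfloor g/3\rfloor$, then $\rho+k\geq0$ by Theorem~\ref{main}. This proves the first assertion. The second follows, since every component has codimension at most $-\rho$ by Steffen's theorem \cite{St}.
\end{proof}

\section{Miscellany}

\begin{subsct}\emph{Weierstrass points.}
Let $H$ be a numerical semigroup with gaps $\ell_1<\dots<\ell_g$ and weight $w:=\sum(\ell_j-j)$. Let $\M^H_{g,1}$ be the locus of pointed curves with Weierstrass semigroup $H$. As in \cite{EH2}, a point of this locus is \emph{dimensionally proper} if the locus has codimension $w$ there. Eisenbud and Harris proved that such points exist for many $H$. In small weight there are no others.
\end{subsct}

\begin{corollary}\label{weierstrass}
Every component of $\M^H_{g,1}$ has codimension at least $\min(w,\lfloor g/3\rfloor)$. Every Weierstrass point of weight at most $g/3$ is dimensionally proper.
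\end{corollary}

\begin{proof}
Take $r=g-1$, $d=2g-2$ and $a=(\ell_1-1,\dots,\ell_g-1)$, so that $\rho=-w$. The canonical series is the only one of this rank and degree. Hence $\G^r_d(a)\to\M_{g,1}$ is injective, and $\M^H_{g,1}$ is open in its image. So every component has codimension at most $w$, by \ref{series}. The lower bound follows from Theorem~\ref{main}.
\end{proof}

\begin{example}\label{sharp}
The number $1/3$ in Theorem~\ref{main} cannot be replaced by any number greater than $1/2$. Let $g\geq5$ and $m:=\lfloor(g+3)/4\rfloor$. The curves with a pencil of degree $m$ form a locus of dimension $2g+2m-5$. Its codimension is $g+2-2m\leq g/2+2$. The symmetric square of the pencil is a series of rank $2$ and degree $2m$, and for these series
\[
3g-3+\rho=g+6m-9<2g+2m-5.
\]
So they lie on a component of $\G^2_{2m}$ of excessive dimension, whose image has codimension at most $g/2+2$. Passing to residual series gives the examples for the Hilbert scheme in \cite{BF}.
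\end{example}

\begin{remark}
The number $1/3$ enters the proof twice. It is the limit set by Harer stability in Lemma~\ref{nonempty}. It also reflects the genus of the tails: since $\M_2$ is affine, Lemma~\ref{projective} is false in genus $2$. We do not know whether Theorem~\ref{main} holds for all $k\leq g/2$.
\end{remark}

\end{document}
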